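\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\lev}{lev}

\begin{document}
\title{Relations among tautological cycles of fixed dimension on $\Mbar_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d$, we prove that the tautological Chow groups $R_d(\Mbar_{g,n})$, for all $g$ and $n$, have a presentation whose generators and relations are glued from finitely many moduli spaces. This confirms an expectation of Graber and Vakil. The same holds in cohomology and in the Gorenstein quotient. The proof does not give an explicit list of the spaces needed.
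\end{abstract}
\maketitle

\section{Introduction}

The tautological ring of $\Mbar_{g,n}$ is the subring of the rational Chow ring spanned by \emph{decorated strata}, that is, by monomials in $\psi$ and $\kappa$ classes pushed forward along gluing maps. We write $R_d(\Mbar_{g,n})$ for its part of dimension $d$. The relations among decorated strata were determined in genus zero by Keel \cite{Keel} and Kontsevich--Manin \cite{KM}, and in genus one by Petersen \cite{Petersen}, following Getzler \cite{Getzler}. Pixton \cite{Pixton} proposed a complete list in all genera. His relations hold \cite{PPZ,Janda}, but they are incomplete in cohomology \cite{CKPPPS}, and a counterexample to their completeness in Chow has been announced \cite{OpenAI}.

For fixed $d$, the generators of $R_d(\Mbar_{g,n})$ have a description that does not depend on $g$ or $n$. Call a stable graph, or a decorated stratum, \emph{$N$-small} if every vertex $v$ satisfies $2g_v-2+n_v\le N$. By Theorem~$\star$ of Graber and Vakil \cite{GV}, in the strong form due to Faber and Pandharipande \cite{FP}, the $(d+1)$-small decorated strata span $R_d(\Mbar_{g,n})$.

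Relations also propagate. A relation among decorated strata of $\Mbar_{g',n'}$ can be \emph{inserted} in place of a vertex of type $(g',n')$ in any decorated graph, and the result is a relation on a larger space. Graber and Vakil \cite[\S5]{GV} expected the relations among their generators to be generated in low genus. We formulate this as follows.

\begin{question}\label{q:Main}
Fix $d$. Is there an $N$ such that, for all $g$ and $n$, every relation among $N$-small decorated strata in $R_d(\Mbar_{g,n})$ is a sum of relations inserted from spaces $\Mbar_{g',n'}$ with $2g'-2+n'\le N$?
\end{question}

Graber and Vakil note that the cross-ratio relations suffice for $d\le1$, and suggest that only Getzler's relation has to be added for $d=2$. The results quoted above answer the question if one restricts to $g\le1$. Pixton's list has infinitely many members in each dimension, so its completeness in a given dimension would not immediately give an answer.

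The analogous question for the whole homology group is easier. By Harer's vanishing theorem \cite{Harer}, the boundary of $\Mbar_{g,n}$ has the same $H_{2d}$ as $\Mbar_{g,n}$ once $2g-2+n>2d+2$ (see \cite{AC}), and the weight spectral sequence turns this into a presentation. Canning, Larson and Payne \cite{CLP} proved that $H_{2d}(\Mbar_{g,n},\Q)$ is tautological for $d\le7$, so the cohomological version of Question \ref{q:Main} has a positive answer in that range. This approach does not extend to all $d$, since even homology is not always tautological \cite{GP}.

We answer the question in every dimension.

\medskip

\noindent\textbf{Theorem \ref{thm:Main}.} \textit{For every $d\ge0$ there is an $N$ with the following property. For all $g$ and $n$, the $N$-small decorated strata of dimension $d$ span $R_d(\Mbar_{g,n})$, and every relation among them is a sum of relations inserted from spaces $\Mbar_{g',n'}$ with $2g'-2+n'\le N$.}

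\subsection{Dilaton-stable ideals and the proof of Theorem \ref{thm:Main}}
We prove a more general statement. The \emph{dilaton operator} $\Psi(x)=\psi_{n+1}\cdot\pi^*x$ adds a marked point and preserves the dimension of a cycle. By a \emph{dilaton-stable ideal} we mean a system of subspaces of the tautological groups that is preserved by gluing and by $\Psi$ (Definition \ref{Def:Ideal}). Examples are zero, the kernel of the cycle class map, and the Gorenstein kernel.

\medskip

\noindent\textbf{Theorem \ref{thm:Strong}} (paraphrased)\textbf{.} \textit{Let $K$ be a dilaton-stable ideal. In each dimension $d$, the quotient $R/K$ has a presentation glued from finitely many moduli spaces, $K$ is finitely generated under gluing, and the ranks of $R/K$ have a rational generating function in $g$ and $n$.}

\medskip

\noindent\textbf{Corollary \ref{cor:Main}.} \textit{Fix $d$. The homologically trivial tautological $d$-cycles on all the spaces $\Mbar_{g,n}$ are spanned by the cycles obtained from finitely many of them by relabeling markings, gluing markings, and attaching three-pointed rational curves. The same is true of the Gorenstein kernel. For fixed $n$, the rank of $R_d(\Mbar_{g,n})$ is a quasi-polynomial in $g$ for $g\gg0$.}

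\subsection{Related work}
A $d$-dimensional decorated stratum has at most $d$ vertices that carry moduli, and our proof filters $R_d(\Mbar_{g,n})$ by the number and genera of these vertices. In genus zero this is the filtration by the number of vertices of valence at least four, due to Ramadas \cite{Ramadas}. Ramadas and Silversmith \cite{RS} computed its second graded piece by rearranging trivalent subtrees and recording only how the markings are distributed. We use the same technique, with trivalent subgraphs of arbitrary genus in place of subtrees.

For fixed $g$, Tosteson \cite{Tosteson} proved that the homology of $\Mbar_{g,n}$ in each degree is finitely presented under attaching rational tails. He used a noetherianity theorem of Sam and Snowden \cite{SS}, and our treatment of the markings is their Gr\"obner argument. Finite generation of homology across all genera is discussed by Chen \cite{Chen}. Once the genus varies, the gluing operations are no longer noetherian (Remark \ref{rem:NotNoeth}). We restore noetherianity with $\Psi$, which lets vector fields on a line act on the genera of the trivalent subgraphs. Noetherianity of tensor modules over such vector fields is a theorem of Feigin, Kanel-Belov and Khoroshkin \cite{FKK}. We need a version that also involves the markings, and we prove it directly.

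\subsection{Outline of the paper}
Section \ref{sec:Setup} collects the known results that we use and states the theorems precisely. Section \ref{sec:Outline} describes the proof of Theorem \ref{thm:Strong}, which occupies Sections \ref{sec:Filtration}--\ref{sec:End}. Section \ref{sec:Conj} discusses the size of $N$.

\section{Background and notation}\label{sec:Setup}

We work over $\mathbb{C}$, with rational coefficients. Markings may be labeled by any finite set $M$, and $[n]=\{1,\dots,n\}$. We write $R_d(g,M)$ for $R_d(\Mbar_{g,M})$ and put $\chi(g,M)=2g-2+|M|$. The map forgetting a marking $p$ is $\pi_p$, and the gluing map of a stable graph $\Gamma$ is $\xi_\Gamma$. For $S\subseteq M$ with $|S|\ge2$, we write $\delta_S$ for the divisor of curves with a rational tail whose markings are $S$.

We use the following four facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} \cite[Appendix A]{GP}. The tautological groups are finite-dimensional. They are closed under products, gluing pushforwards, and forgetful pullbacks and pushforwards. The pullback of a tautological class under $\xi_\Gamma$ is a sum of exterior products of tautological classes.

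\item\label{F2} \cite{FP}; see also \cite[Theorem 5]{CGJZ}. If $\chi(g,M)>d+1$, then $R_d(g,M)$ is spanned by decorated strata with at least one edge.

\item\label{F3} \cite{HT}, \cite[\S5.5]{GV}. Call a stable graph \emph{trivalent} if all its vertices have genus $0$ and valence $3$. Any two trivalent graphs of type $(g,M)$ are joined by a sequence of moves, each of which contracts a non-loop edge and then re-expands the resulting four-valent vertex. Hence all of them define the same class $\pt_{g,M}=\xi_{\Gamma*}(1)$. This class has degree $1$ and spans $R_0(g,M)$.

\item\label{F4} \cite{CJ}; see \cite[\S\S2--3]{CGJZ} for this form. Let $g\ge1$, and let $(a_i)_{i\in M}$ be integers with sum zero. There is a divisor class
\[
\Theta(a)=\frac12\sum_{i\in M}a_i^2\psi_i-\frac12\sum_{|S|\ge2}\Big(\sum_{i\in S}a_i\Big)^2\delta_S+\cdots,
\]
where the omitted terms are multiples of boundary divisors with two vertices of positive genus, such that $\Theta(a)^{g+1}$ is a linear combination of decorated strata whose graphs are not trees.
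\end{enumerate}

For $p\notin M$, the dilaton operator is
\[
\Psi_p\colon R_d(g,M)\to R_d(g,M\sqcup\{p\}),\qquad \Psi_px=\psi_p\cdot\pi_p^*x.
\]
Let $\Gamma_v$ be $\Gamma$ with a leg $p$ added at the vertex $v$. The preimage of a stratum under $\pi_p$ has one piece for each vertex, and $\psi_p$ pulls back to $\psi_p$ under gluing maps. Therefore
\begin{equation}\label{eq:Leibniz}
\Psi_p\,\xi_{\Gamma*}\Big(\bigotimes_vx_v\Big)=\sum_v\xi_{\Gamma_v*}\Big(\Psi_px_v\otimes\bigotimes_{v'\ne v}x_{v'}\Big).
\end{equation}
Since $\psi_p$ has degree $\chi(g,M)$ on the fibers of $\pi_p$, fact \ref{F3} gives
\begin{equation}\label{eq:Dilaton}
\Psi_p\,\pt_{g,M}=\chi(g,M)\,\pt_{g,M\sqcup\{p\}}.
\end{equation}

\begin{Def}\label{Def:Ideal}
A \emph{dilaton-stable ideal} $K$ is a system of subspaces $K_d(g,M)\subseteq R_d(g,M)$ such that:
\begin{itemize}
\item $K$ is preserved by relabeling the markings and by the operators $\Psi_p$, and
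\item $\xi_{\Gamma*}(\bigotimes_vx_v)\in K$ whenever all the $x_v$ are tautological and one of them is in $K$.
\end{itemize}
\end{Def}

The homologically trivial tautological classes form such an ideal. So does the \emph{Gorenstein kernel}, which consists of the tautological classes pairing to zero with all tautological classes. This follows from \ref{F1} and the projection formula.

\begin{Def}\label{Def:Truncation}
Let $K$ be a dilaton-stable ideal and let $V=R/K$. For a stable graph $\Gamma$, let $V_d(\Gamma)$ be the part of $\bigotimes_vV(g_v,M_v)$ of total dimension $d$, where $M_v$ is the set of half-edges at $v$. A \emph{morphism} $f\colon\Gamma\to\Gamma'$ is a contraction of some edges followed by an isomorphism. It induces a gluing map $f_*\colon V_d(\Gamma)\to V_d(\Gamma')$. We set
\[
V_d^{[N]}(g,M)=\Big(\bigoplus_\Gamma V_d(\Gamma)\Big)\Big/\big\langle x-f_*x\big\rangle,
\]
where $\Gamma$ runs over the $N$-small graphs of type $(g,M)$ and $f$ over the morphisms between them. Gluing defines a map
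\[
\beta\colon V_d^{[N]}(g,M)\to V_d(g,M).
\]
\end{Def}

The space $V_d^{[N]}$ is built from the finitely many moduli spaces with $\chi\le N$. If $\chi(g,M)\le N$, then the graph without edges is $N$-small and receives a unique morphism from every other graph, so $\beta$ is an isomorphism.

\begin{Def}\label{Def:Pattern}
Let $L$ and $M$ be finite sets, called \emph{inputs} and \emph{outputs}. A \emph{pattern} $\phi\colon L\to M$ is a partition of $L\sqcup M$ into \emph{blocks} $B$, each with a genus $\gamma_B\in\Z_{\ge0}$, such that:
\begin{itemize}
\item every block contains an input, and
\item $\chi(B):=2\gamma_B-2+|B|\ge0$ for every block.
\end{itemize}
Its \emph{degree} is $\deg\phi=\sum_B(\gamma_B+|B\cap L|-1)\ge0$.

We picture a block as a connected oriented surface of genus $\gamma_B$ with boundary circles labeled by $B$, and we compose patterns by gluing surfaces. Both $\sum_B\chi(B)$ and the degree are additive under composition. A \emph{module} is a functor from the resulting category to $\Q$-vector spaces.
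\end{Def}

The spaces $R_d(M)=\bigoplus_gR_d(g,M)$ form a module, graded by genus. To apply $\phi$ to $x\in R_d(g,L)$, glue to $x$ a vertex with class $\pt_{\gamma_B,B}$ for each block with $\chi(B)>0$. A block with $\chi(B)=0$ is a cylinder, and it either joins two markings or relabels one. By \ref{F3}, this is compatible with composition. For a dilaton-stable ideal, $K_d$ is a submodule of $R_d$, so $V_d$ is a module as well.

For $N\ge2$, we make $V_d^{[N]}$ a module in the same way, attaching a trivalent graph of type $(\gamma_B,B)$ for each block with $\chi(B)>0$. The choice of trivalent graph does not matter. Indeed, two graphs related by a move in \ref{F3} contract to the same $N$-small graph, and all points of $\Mbar_{0,4}$ have the same class. The map $\beta$ is then a map of modules.

\begin{thm}\label{thm:Strong}
Let $K$ be a dilaton-stable ideal, let $V=R/K$, and let $d\ge1$.
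\begin{enumerate}[label=(\alph*)]
\item For every sufficiently large $N$, the map $\beta\colon V_d^{[N]}(g,M)\to V_d(g,M)$ is an isomorphism for all $g$ and $M$.
\item The module $K_d$ is finitely generated.
\item The series $\sum_{g,n}\dim V_d(g,[n])\,s^gt^n$ is a rational function, with denominator of the form $(1-s^A)^Bq(t)$, where $q(0)\ne0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:Main}
For every $d\ge0$ there is an $N$ with the following property. For all $g$ and $n$, the $N$-small decorated strata of dimension $d$ span $R_d(\Mbar_{g,n})$, and every relation among them is a sum of relations inserted from spaces $\Mbar_{g',n'}$ with $2g'-2+n'\le N$.
\end{thm}

\begin{proof}
For $d=0$, fact \ref{F3} shows that $N=2$ works. For $d\ge1$, take $K=0$ and $N$ as in Theorem \ref{thm:Strong}(a). Let $S$ be the formal span of the isomorphism classes of $N$-small decorated graphs of type $(g,n)$ and dimension $d$, modulo the inserted relations. Given an element of $R_d(\Gamma)$ with $\Gamma$ $N$-small, write each tensor factor in terms of decorated strata and substitute these into $\Gamma$. Two choices differ by inserted relations, so we obtain a surjection $R_d^{[N]}(g,[n])\to S$. Its composite with $S\to R_d(g,[n])$ is the isomorphism $\beta$. Hence $S\to R_d(g,[n])$ is an isomorphism.
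\end{proof}

Every pattern acts by a sequence of relabelings, gluings of two markings, and attachments of three-pointed rational curves. Parts (b) and (c) of Theorem \ref{thm:Strong}, together with \ref{F3} for $d=0$, therefore give:

\begin{cor}\label{cor:Main}
Fix $d$. The homologically trivial tautological $d$-cycles on all the spaces $\Mbar_{g,n}$ are spanned by the cycles obtained from finitely many of them by relabeling markings, gluing markings, and attaching three-pointed rational curves. The same is true of the Gorenstein kernel. For fixed $n$, the rank of $R_d(\Mbar_{g,n})$ is a quasi-polynomial in $g$ for $g\gg0$.
\end{cor}

\section{Proof of Theorem \ref{thm:Strong}}

\subsection{Outline of proof}\label{sec:Outline}
We compare $R_d$ with the following combinatorial modules.

\begin{Def}\label{Def:Standard}
For a nonempty finite set $L$, let $\PP_L(M)$ be the vector space with basis the patterns $L\to M$. Then $\PP_L$ is a module, graded by degree. Given $\lambda\colon L\to\Z_{\ge0}$, define the \emph{weight} of a block to be
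\[
w(B)=\chi(B)+\sum_{i\in B\cap L}\lambda_i\ \ge0,
\]
and define
\[
\Psi_p^\lambda\colon\PP_L(M)\to\PP_L(M\sqcup\{p\}),\qquad\Psi_p^\lambda\phi=\sum_Bw(B)\,\phi_{B,p},
\]
where $\phi_{B,p}$ is $\phi$ with a new output $p$ placed in the block $B$.
\end{Def}

The proof has three steps.
\begin{enumerate}[label=(\roman*)]
\item We filter $R_d$ according to the vertices that carry moduli (Section \ref{sec:Filtration}).
\item We show that, after a correction, $\Psi$ acts nilpotently on each such vertex in the associated graded (Lemma \ref{lem:Nilpotent}). This refines the filtration to a finite one whose graded pieces are subquotients of modules $\PP_L$, with $\Psi_p$ acting as some $\Psi^\lambda_p$.
\item We show that graded submodules of $\PP_L$ preserved by the $\Psi^\lambda_p$ are finitely generated (Lemma \ref{lem:Noeth}).
\end{enumerate}
We do not need to know what the relations are. They are preserved by $\Psi$, so (ii) and (iii) force them to be finitely generated.

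\begin{rem}\label{rem:NotNoeth}
Step (iii) fails for arbitrary submodules. Take $L=\{1,2,3\}$, and let $\phi_\gamma$ consist of a cylinder from $1$ to a single output, together with a block $\{2,3\}$ of genus $\gamma$. No composition can alter a block without outputs. So the submodule generated by all the $\phi_\gamma$ is not finitely generated. The operator $\Psi_p^\lambda$ helps because it places an output on such a block.
\end{rem}

\subsection{The level filtration}\label{sec:Filtration}
In a class $\xi_{\Gamma*}(\bigotimes_vx_v)$ with homogeneous tautological factors, call $v$ a \emph{moving} vertex if $x_v$ has positive dimension.

\begin{Def}\label{Def:Seed}
A \emph{seed} of dimension $d\ge1$ is a tuple $c=(c_1,\dots,c_r)$ with $c_j\in R_{d_j}(g_j,L_j)$, where $d_j\ge1$, $L_j\ne\emptyset$ and $\sum_jd_j=d$. Its \emph{level} is
\[
\lev(c)=\sum_j(g_j-1).
\]
Put $L=\bigsqcup_jL_j$. A pattern $\phi\colon L\to M$ is \emph{connecting} if gluing its blocks to $r$ vertices with half-edges $L_1,\dots,L_r$ gives a connected graph. In that case, placing the $c_j$ at these vertices and point classes at the blocks with $\chi(B)>0$ gives a class
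\begin{equation}\label{eq:Genus}
\phi(c)\in R_d(g,M),\qquad g=\lev(c)+1+\deg\phi.
\end{equation}
Let $F_\ell\subseteq R_d$ be the span of the classes $\phi(c)$ with $\lev(c)\le\ell$, and let $R_d^\circ=\bigcup_\ell F_\ell$.
\end{Def}

Suppose that $\xi_{\Gamma*}(\bigotimes_vx_v)$ has dimension $d\ge1$ and that $\Gamma$ has at least one half-edge. By \ref{F3}, we may collapse each connected cluster of non-moving vertices to a block. The class is then a multiple of some $\phi(c)$, where $c$ lists the classes at the moving vertices. In view of \ref{F2},
\begin{equation}\label{eq:AlmostAll}
R_d^\circ(g,M)=R_d(g,M)\quad\text{unless $M=\emptyset$ and $2g-2\le d+1$.}
\end{equation}

For $x\in R_e(g,M)$ and $\lambda\colon M\to\Z_{\ge0}$, we define the corrected dilaton operator
\[
E_p^\lambda x=\Big(\psi_p-\sum_{i\in M}\lambda_i\,\delta_{\{i,p\}}\Big)\cdot\pi_p^*x.
\]
Note that $\delta_{\{i,p\}}\cdot\pi_p^*x$ is $x$ with a three-pointed rational curve attached at $i$. Now let $c$ be a seed, and let $\lambda\colon L\to\Z_{\ge0}$ have restrictions $\lambda^j$ to the sets $L_j$. Let $\phi^+$ be $\phi$ together with a cylinder from a new input $p$ to a new output $p$. Then
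\begin{equation}\label{eq:Key}
\Psi_p\big(\phi(c)\big)=(\Psi_p^\lambda\phi)(c)+\sum_{j=1}^r\phi^+\big(c_1,\dots,E_p^{\lambda^j}c_j,\dots,c_r\big).
\end{equation}
For $\lambda=0$, this is \eqref{eq:Leibniz} and \eqref{eq:Dilaton}. The general case follows because attaching a three-pointed rational curve at an input $i$ has the same effect as placing $p$ in the block of $i$.

For each $e\ge1$, fix bases of the finitely many spaces $R_e(g,[m])$ with $m\ge1$ and $2g-2+m\le e+1$. Call a seed \emph{basic} if all its entries belong to these bases. There are finitely many basic seeds of each dimension.

\begin{lem}\label{lem:Filtration}
The level filtration has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $F_\ell$ is a submodule preserved by $\Psi_p$, and hence by every $E_p^\lambda$.
\item A class $\xi_{\Gamma*}(\bigotimes_vx_v)$ of genus $g$ lies in $F_{g-2}$ if it has at least two moving vertices, or a moving vertex of genus less than $g$.
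\item If some entry $c_j$ of a seed $c$ lies in $F_{g_j-2}$, then $\phi(c)\in F_{\lev(c)-1}$.
\item $F_\ell$ is spanned by the classes $\phi(c)$ with $c$ basic and $\lev(c)\le\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:Key}. For (b), the level is $\sum_jg_j-r$, and $\sum_jg_j\le g$.

If $c_j=\phi'(c')$, then $\phi(c)$ is obtained by applying a connecting pattern to the seed in which $c_j$ is replaced by the entries of $c'$. That seed has level $\lev(c)-(g_j-1)+\lev(c')$. This proves (c).

For (d), apply \ref{F2} repeatedly to $c_j$. Each application adds an edge, so the process stops. It expresses $c_j$ as a combination of classes $\phi'(c')$ with $c'$ basic. By \eqref{eq:Genus} we have $\lev(c')\le g_j-1$, so these substitutions do not raise the level.
\end{proof}

\subsection{Proofs of the two main lemmas}\label{sec:Lemmas}

\begin{lem}\label{lem:Nilpotent}
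Let $x\in R_e(g,M)$ with $e\ge1$ and $M\ne\emptyset$. There are an integer $\nu\ge1$, new markings $p_1,\dots,p_\nu$, and functions $\lambda^{(k)}\colon M\sqcup\{p_1,\dots,p_k\}\to\Z_{\ge0}$ such that the sequence
\[
x^{(0)}=x,\qquad x^{(k+1)}=E_{p_{k+1}}^{\lambda^{(k)}}x^{(k)}\quad(0\le k<\nu)
\]
satisfies $x^{(\nu)}\in F_{g-2}$.
\end{lem}

The case $g=0$ is Proposition \ref{prop:Genus0}, and the case $g\ge1$ is Proposition \ref{prop:HigherGenus}. In both we fix a marking $o\in M$ and use the following formula. Let $y$ be a tautological class and let $\xi_S$ be the gluing map onto $\delta_S$. By \ref{F1}, we can write $\xi_S^*y=\sum_ky_k'\otimes y_k''$ with homogeneous tautological factors, where $y_k'$ lives on the rational tail. For a new marking $q$, the projection formula gives
\begin{equation}\label{eq:Tail}
\delta_{S\cup\{q\}}\cdot\pi_q^*y=\sum_k(\xi_{S\cup\{q\}})_*\big(\pi_q^*y_k'\otimes y_k''\big).
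\end{equation}
In every term on the right, the rational tail is a moving vertex.

\begin{prop}\label{prop:Genus0}
Let $g=0$ and $M'=M\setminus\{o\}$. Put
\[
y=\Big(\psi_p-\sum_{i\in M'}\delta_{\{i,p\}}\Big)\cdot\pi_p^*x,\qquad
z=\Big(\psi_q-\sum_{i\in M'}\delta_{\{i,q\}}\Big)\cdot\pi_q^*y.
\]
Then $z\in F_{-2}$. In particular, Lemma \ref{lem:Nilpotent} holds with $\nu=2$.
\end{prop}

\begin{proof}
The usual boundary expression for $\psi_q$, relative to the markings $o$ and $p$, is $\psi_q=\sum_{\emptyset\ne S\subseteq M'}\delta_{S\cup\{q\}}$. Thus
\[
z=\sum_{S\subseteq M',\ |S|\ge2}\delta_{S\cup\{q\}}\cdot\pi_q^*y.
\]
Fix $S$ and apply \eqref{eq:Tail}. A term with $\dim y_k''>0$ has two moving vertices, so it lies in $F_{-2}$. By \ref{F3}, the terms of $\xi_S^*y$ with $\dim y_k''=0$ add up to $y'\otimes\pt$, where $y'$ is the pushforward of $\xi_S^*y$ to the first factor. It remains to show that $y'=0$.

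\smallskip
\noindent\textbf{Case I: $S=M'$.} The second component carries only $o$, $p$ and the node. Hence $\psi_p$ and all the $\delta_{\{i,p\}}$ with $i\in M'$ pull back to zero, and $\xi_S^*y=0$.

\smallskip
\noindent\textbf{Case II: $S\ne M'$.} The second component remains stable when $p$ is forgotten. The divisors $\delta_{\{i,p\}}$ with $i\in S$ do not meet $\delta_S$. So $\xi_S^*y$ is the product of a class pulled back under $\mathrm{id}\times\pi_p$ and the divisor class
\[
\psi_p-\sum_{i\in M'\setminus S}\delta_{\{i,p\}}
\]
on the second factor. A fiber of $\mathrm{id}\times\pi_p$ is a genus zero curve with $|M'\setminus S|+2$ markings, so this divisor has degree zero on it. Hence $(\mathrm{id}\times\pi_p)_*\xi_S^*y=0$, and therefore $y'=0$.
\end{proof}

Now let $g\ge1$. Define
\[
\omega_i=\psi_i-\sum_{S\ni i}\delta_S,\qquad
\Delta_{ij}=\sum_{S\ni i,j}\delta_S,\qquad
\epsilon_i=\omega_i-(2g-2)\Delta_{oi}.
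\]
The class $\omega_i$ is the pullback of $\psi_i$ from $\Mbar_{g,\{i\}}$, and $\Delta_{ij}$ is the pullback of $\delta_{\{i,j\}}$ from $\Mbar_{g,\{i,j\}}$. So all three classes are compatible with forgetful pullback. We have
\begin{equation}\label{eq:Push}
\omega_q\Delta_{iq}=\omega_i\Delta_{iq},\qquad\pi_{q*}\Delta_{iq}=1,\qquad\pi_{q*}\omega_q=2g-2.
\end{equation}
Let $\BB$ be the span of the decorated strata with no vertex of genus $g$. By \ref{F1}, it is an ideal of the tautological ring, and it is preserved by pullback and pushforward along the maps forgetting markings other than $o$.

On a fixed pointed curve, $\epsilon_i$ is a divisor of degree zero, so its large exterior powers vanish by a theorem of Voevodsky \cite{Voevodsky}. We need a version of this over the moduli space, with tautological boundary terms. We obtain it by taking a coefficient of \ref{F4} and pushing forward, as in \cite{CGJZ}.

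\begin{prop}\label{prop:Smash}
Let $\nu=(g+1)(3g-1)$. For distinct markings $p_1,\dots,p_\nu$ other than $o$, we have $\epsilon_{p_1}\cdots\epsilon_{p_\nu}\in\BB$.
\end{prop}

\begin{proof}
First take the set of markings to be $\{o\}\sqcup P\sqcup Q$, with $|P|=|Q|=g+1$. Modulo $\BB$,
\[
\Theta(a)\equiv\frac12\sum_ia_i^2\omega_i-\sum_{\{i,j\}}a_ia_j\Delta_{ij}.
\]
Substitute $a_o=-\sum_{i\ne o}a_i$. For distinct $i,j\in P\sqcup Q$, the coefficient of $a_ia_j$ on the right becomes $-\eta_{ij}$, where
\[
\eta_{ij}=\Delta_{ij}-\Delta_{oi}-\Delta_{oj}-\omega_o.
\]
By \ref{F4}, the $(g+1)$st power of this polynomial takes values in $\BB$ at all integer points, so all its coefficients lie in $\BB$. The coefficient of $\prod_{i\in P\sqcup Q}a_i$ gives
\begin{equation}\label{eq:Matchings}
\sum_\mu\prod_{\{i,j\}\in\mu}\eta_{ij}\in\BB,
\end{equation}
where $\mu$ runs over the perfect matchings of $P\sqcup Q$.

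Multiply \eqref{eq:Matchings} by $\prod_{q\in Q}\omega_q$ and push forward along the map forgetting $Q$. By \eqref{eq:Push},
\[
\pi_{q*}(\omega_q\eta_{iq})=\epsilon_i-(2g-1)\omega_o.
\]
So each of the $(g+1)!$ matchings that pair $P$ with $Q$ contributes $\prod_{p\in P}(\epsilon_p-(2g-1)\omega_o)$.

Any other matching contains a pair $\{q,q'\}\subseteq Q$. Its contribution is divisible by $\pi_{q*}\pi_{q'*}(\omega_q\omega_{q'}\eta_{qq'})$, which is the sum of $\pi_{q*}(\omega_q^2)$ and a multiple of $\omega_o$. Both of these divisor classes are pulled back from $\Mbar_{g,\{o\}}$. For the first, this holds because the universal curve maps birationally onto the pullback of the universal curve over $\Mbar_{g,\{o\}}$.

Let $\mathfrak m$ be the ideal generated by the tautological classes of positive codimension pulled back from $\Mbar_{g,\{o\}}$. We have shown that $\prod_{p\in P}\epsilon_p\in\BB+\mathfrak m$. Divide $p_1,\dots,p_\nu$ into $3g-1$ sets of size $g+1$, pull back this statement for each set, and multiply. The product lies in $\BB+\mathfrak m^{3g-1}$, and $\mathfrak m^{3g-1}=0$ because $\dim\Mbar_{g,\{o\}}=3g-2$.
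\end{proof}

\begin{prop}\label{prop:HigherGenus}
For $g\ge1$, Lemma \ref{lem:Nilpotent} holds with $\nu=(g+1)(3g-1)$, $\lambda^{(k)}_o=2g-1$, and $\lambda^{(k)}_i=1$ for $i\ne o$.
\end{prop}

\begin{proof}
For these values of $\lambda$, the difference between $\epsilon_p$ and $\psi_p-\sum_i\lambda_i\delta_{\{i,p\}}$ is a combination of divisors $\delta_{S\cup\{p\}}$ with $|S|\ge2$. By \eqref{eq:Tail} and Lemma \ref{lem:Filtration}(b),
\[
E_p^\lambda y\equiv\epsilon_p\cdot\pi_p^*y\pmod{F_{g-2}}
\]
for every tautological class $y$ of genus $g$ and dimension $e$. Since $E_p^\lambda$ preserves $F_{g-2}$, induction gives
\[
x^{(\nu)}\equiv\epsilon_{p_1}\cdots\epsilon_{p_\nu}\cdot\pi_{p_\nu}^*\cdots\pi_{p_1}^*x\pmod{F_{g-2}}.
\]
The right side lies in $\BB$ by Proposition \ref{prop:Smash}. A decorated stratum of dimension $e\ge1$ with no vertex of genus $g$ has a moving vertex of smaller genus. So the right side lies in $F_{g-2}$.
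\end{proof}

This proves Lemma \ref{lem:Nilpotent}. The second lemma is purely combinatorial.

\begin{lem}\label{lem:Noeth}
Let $\lambda\colon L\to\Z_{\ge0}$, and let $J\subseteq\PP_L$ be a graded submodule preserved by the operators $\Psi_p^\lambda$. Then $J$ is finitely generated as a module. If $J_k([n])$ denotes the part of $J([n])$ of degree $k$, then $\sum_{k,n}\dim J_k([n])\,s^kt^n$ is rational, with denominator as in Theorem \ref{thm:Strong}(c).
\end{lem}

\begin{proof}
Put $m=|L|$. For each partition $\Pi$ of $L$, number its parts $1,\dots,b$ once and for all. A pattern $L\to[n]$ is then described by a triple $(\Pi,\gamma,u)$. Here $\gamma\in\Z_{\ge0}^b$ lists the genera, and the word $u\colon[n]\to[b]$ records the block of each output.

\medskip
\noindent\textbf{Step 1: A total order.} Call a block \emph{frozen} if its weight is zero, and \emph{active} otherwise. Frozen blocks are cylinders. The \emph{type} of a pattern is the pair $(\Pi,Z)$, where $Z$ is the set of frozen blocks. Totally order the finitely many types so that a larger $b$ gives a larger type and, for equal $b$, a larger $|Z|$ gives a larger type.

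Let $\gamma^\downarrow$ be the nonincreasing rearrangement of $\gamma$. We order the patterns $L\to[n]$ first by type, then by $\gamma^\downarrow$, then by $\gamma$, and then by $u$. The last three comparisons are lexicographic. The \emph{leading pattern} of a nonzero element of $\PP_L([n])$ is the largest pattern occurring in it.

\medskip
\noindent\textbf{Step 2: Adding outputs.} Following \cite{SS}, call a surjection $f\colon[n']\to[n]$ \emph{ordered} if $\min f^{-1}(i)$ increases with $i$. Let $f^*$ be the pattern $[n]\to[n']$ with genus zero blocks $\{i\}\sqcup f^{-1}(i)$. It sends $(\Pi,\gamma,u)$ to $(\Pi,\gamma,u\circ f)$. The set $Z$ can only shrink, so the type stays the same or decreases. If two words first differ in position $i$, then their composites with $f$ first differ in position $\min f^{-1}(i)$. Thus composition with $f$ preserves the order on words. We conclude:
\begin{enumerate}[label=($*$)]
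\item If $z$ has leading pattern $\phi$, and $f^*\phi$ has the same type as $\phi$, then $f^*z$ has leading pattern $f^*\phi$.
\end{enumerate}

\medskip
\noindent\textbf{Step 3: Adding genus.} Let $H_p$ be the pattern with a block of genus one from $p$ to $p$. Let $X_{pq}$ be the pattern with a block of genus zero from $\{p,q\}$ to $\{p,q\}$. Both are the identity on the other labels. If the outputs $p$ and $q$ lie in the same block of $\phi$, then $(H_p-X_{pq})\phi=0$. Otherwise $X_{pq}$ merges two blocks, so $(H_p-X_{pq})\phi\equiv H_p\phi$ modulo patterns with fewer blocks.

Let $a=(a_1\ge\dots\ge a_h>0)$ be a sequence of multiples of $m$, with $0\le h\le m$. Let $C_i$ be the pattern that closes off $p_i$ with a one-element block of genus $a_i-(h-i)\ge1$. Define an operator on $\PP_L([n])$ by
\begin{equation}\label{eq:Ta}
T_a=C_1\cdots C_h\circ\prod_{i<j}(H_{p_i}-X_{p_ip_j})\circ\Psi_{p_h}^\lambda\cdots\Psi_{p_1}^\lambda,
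\end{equation}
with the middle product taken in any fixed order. This operator preserves $J$. None of its factors increases the number of blocks. Modulo patterns with fewer blocks,
\begin{equation}\label{eq:TaFormula}
T_a(\Pi,\gamma,u)\equiv\sum_{\substack{(B_1,\dots,B_h)\\ \text{distinct}}}w(B_1)\cdots w(B_h)\,\Big(\Pi,\ \gamma+\sum_ia_i\mathbf e_{B_i},\ u\Big),
\end{equation}
where the $\mathbf e_B$ are the standard basis vectors. Only tuples of active blocks contribute. Their coefficients are positive, and the resulting patterns have the original type.

\emph{Rank} the active blocks of a pattern $\phi$ by decreasing genus, breaking ties by increasing index. If there are at least $h$ active blocks, let $a*\phi$ be the pattern obtained by adding $a_i$ to the genus of the block of rank $i$.

\smallskip
\noindent\textbf{Claim.} \textit{If $z$ has leading pattern $\phi$ with at least $h$ active blocks, then $T_az$ has leading pattern $a*\phi$.}

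\begin{proof}[Proof of claim]
We first show that $a*\phi$ is the largest pattern in \eqref{eq:TaFormula}. Pad $a$ with zeros, and suppose that $B$ is ranked before $B'$ but receives a strictly smaller entry of $a$. Exchange the two entries. If $\gamma_B>\gamma_{B'}$, then the genus of $B$ after the exchange exceeds both genera before it, so the sorted genus vector increases. If $\gamma_B=\gamma_{B'}$, then the sorted vector is unchanged and the unsorted vector increases. So the maximum is $a*\phi$, and its coefficient is positive.

Next let $\phi'<\phi$ be another pattern in $z$. If its type is smaller than that of $\phi$, the same is true of every pattern in $T_a\phi'$. If the types agree, it suffices to show that $a*\phi'<a*\phi$. Let $\gamma'$ and $\gamma$ be the genus vectors. The operation $a*$ adds $a$ to the sorted vector and does not change the word. This settles the cases $(\gamma')^\downarrow\ne\gamma^\downarrow$ and $\gamma'=\gamma$.

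In the remaining case $\gamma'$ is a rearrangement of $\gamma$, and $\gamma'_j<\gamma_j$ at the first index $j$ where they differ. The rank of an active block is one more than the number of active blocks that have larger genus, or equal genus and smaller index. Hence the active blocks with index less than $j$ have the same rank in $\phi$ and $\phi'$, while block $j$ is ranked earlier in $\phi$ than in $\phi'$. Since $a$ is nonincreasing, the new genus vectors agree before $j$, and the strict inequality at $j$ persists.
\end{proof}

\noindent\textbf{Step 4: A well partial order.} If $\phi$ has $b'$ active blocks, its \emph{gaps} are the numbers $\gamma^\downarrow_i-\gamma^\downarrow_{i+1}$ for $1\le i\le b'$, where $\gamma^\downarrow_{b'+1}=0$. Its \emph{flagged word} is $u$ with a flag on the first occurrence of each letter. For patterns with possibly different numbers of outputs, write $\phi\preceq\phi'$ if:
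\begin{itemize}
\item they have the same type, the same ranking, and the same set of letters in their words;
\item each gap of $\phi'$ exceeds the corresponding gap of $\phi$ by a nonnegative multiple of $m$; and
\item the flagged word of $\phi$ is a subsequence of the flagged word of $\phi'$.
\end{itemize}
There are finitely many possibilities for the data in the first condition and for the gaps modulo $m$. By Dickson's lemma and Higman's lemma \cite{Higman}, every set of patterns therefore has finitely many $\preceq$-minimal elements, and each of its members lies above one of them.

Suppose that $\phi=(\Pi,\gamma,u)\preceq\phi'=(\Pi,\gamma',u')$. Then $a=(\gamma')^\downarrow-\gamma^\downarrow$ is a nonincreasing sequence of nonnegative multiples of $m$, with at most $b'$ nonzero entries. Let $\iota\colon[n]\to[n']$ be an increasing map exhibiting the subsequence. Put $f(\iota(i))=i$. For $j$ outside the image of $\iota$, let $f(j)$ be the position in $u$ of the first occurrence of the letter $u'(j)$. Since $\iota$ matches first occurrences with first occurrences, $\min f^{-1}(i)=\iota(i)$. Thus $f$ is ordered, and $\phi'=f^*(a*\phi)$. By the Claim and ($*$), if $z$ has leading pattern $\phi$, then $f^*T_az$ has leading pattern $\phi'$.

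\medskip
\noindent\textbf{Step 5: Conclusion.} Let $\operatorname{in}(J)$ be the set of leading patterns of nonzero homogeneous elements of $J$. By Step 4, it is closed upward under $\preceq$. Choose homogeneous $z_1,\dots,z_r\in J$ whose leading patterns are its minimal elements. Every pattern in $\operatorname{in}(J)$ is then the leading pattern of some $f^*T_az_i$. There are finitely many patterns of each degree with a given set of outputs, so subtracting leading terms shows that the elements $f^*T_az_i$ span $J$. By \eqref{eq:Ta}, the module $J$ is generated by the finitely many elements
\[
\Psi_{p_h}^\lambda\cdots\Psi_{p_1}^\lambda z_i,\qquad 0\le h\le m,\quad 1\le i\le r.
\]

Finally, $\dim J_k([n])$ is the number of patterns in $\operatorname{in}(J)$ with degree $k$ and $n$ outputs. The set of patterns above a given $\phi$ is the product of a set of genus vectors and a set of words. In terms of gaps, the first factor is a product of arithmetic progressions with difference $m$. The second is a regular language: it is defined by the subsequence condition, the set of letters, and the requirement that the letters of frozen blocks occur no more often than in $\phi$. A nonempty finite intersection of such products has the same form. The degree is an affine function of the gaps with positive coefficients, and a regular language has a rational generating function. Inclusion--exclusion over the minimal elements of $\operatorname{in}(J)$ now gives the last assertion.
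\end{proof}

\subsection{Completion of the proof}\label{sec:End}
Fix $d\ge1$. For each class that occurs in a basic seed of dimension $d$, fix a sequence as in Lemma \ref{lem:Nilpotent}. Let $c=(c_1,\dots,c_r)$ be a basic seed whose entries have sequences of lengths $\nu_1,\dots,\nu_r$. For $0\le k_j<\nu_j$, consider the seed
\[
\big(c_1^{(k_1)},\dots,c_r^{(k_r)}\big).
\]
It has the same level as $c$. Equip it with the function $\lambda$ that restricts, on the markings of the $j$th entry, to the function $\lambda^{(k_j)}$ chosen for $c_j$.

This produces finitely many seeds, including the basic ones. List them as $\sigma_1,\dots,\sigma_\tau$ in order of increasing level and, within each level, in order of decreasing $\sum_jk_j$. Let $\PP^i$ be the span of the connecting patterns for $\sigma_i$. It is a graded submodule of the corresponding $\PP_L$, and it is preserved by $\Psi_p^\lambda$. Let $U_i\subseteq R_d$ be the span of the classes $\phi(\sigma_j)$ with $j\le i$. By Lemma \ref{lem:Filtration}(d),
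\[
0=U_0\subseteq U_1\subseteq\dots\subseteq U_\tau=R_d^\circ,\qquad F_{\lev(\sigma_i)-1}\subseteq U_{i-1}.
\]

\begin{prop}\label{prop:Intertwine}
For $z\in\PP^i$, we have $\Psi_p(z(\sigma_i))\equiv(\Psi_p^\lambda z)(\sigma_i)$ modulo $U_{i-1}$. In particular, every $U_i$ is preserved by $\Psi_p$.
\end{prop}

\begin{proof}
Apply \eqref{eq:Key}. The $j$th term of the sum involves the seed obtained from $\sigma_i$ by increasing $k_j$ by one. If $k_j+1<\nu_j$, this seed comes earlier in the list, up to relabeling. If $k_j+1=\nu_j$, the term lies in $F_{\lev(\sigma_i)-1}$ by Lemmas \ref{lem:Nilpotent} and \ref{lem:Filtration}(c). In both cases it lies in $U_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Strong}]
Let $\PP=\bigoplus_i\PP^i$, graded by genus as in \eqref{eq:Genus}. Let $\rho\colon\PP\to V_d$ be the module map sending $z\in\PP^i$ to the class of $z(\sigma_i)$. Put
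\[
J^i=\{z\in\PP^i: z(\sigma_i)\in U_{i-1}+K_d\}.
\]
This is a graded submodule. It is preserved by $\Psi_p^\lambda$, by Proposition \ref{prop:Intertwine} and the dilaton-stability of $K$. By Lemma \ref{lem:Noeth}, it is finitely generated. If we filter $\ker\rho$ by its intersections with $\PP^1\oplus\dots\oplus\PP^i$, the graded pieces are the $J^i$. Hence $\ker\rho$ is generated by finitely many homogeneous elements.

\medskip
\noindent\textbf{Part (a).} Let $N\ge d+1$ be so large that all these generators, and all entries of all the $\sigma_i$, belong to pairs $(g,M)$ with $\chi(g,M)\le N$. Replacing blocks by trivalent graphs defines a module map
\[
\tilde\rho\colon\PP\to V_d^{[N]}\qquad\text{with}\qquad\beta\circ\tilde\rho=\rho.
\]
Since $\beta$ is an isomorphism when $\chi\le N$, the map $\tilde\rho$ kills the generators of $\ker\rho$. It therefore kills all of $\ker\rho$.

Now let $\chi(g,M)>N$. Then $\rho$ maps onto $V_d(g,M)$ by \eqref{eq:AlmostAll}, so $\beta$ is surjective. For injectivity, it suffices to show that $\tilde\rho$ maps onto $V_d^{[N]}(g,M)$.

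Take an $N$-small graph $\Gamma$ and an element $\bigotimes_vx_v\in V_d(\Gamma)$ with homogeneous factors. Since $\chi(g,M)>N$, the graph has an edge, so every vertex has a half-edge. By Lemma \ref{lem:Filtration}(d) and \eqref{eq:AlmostAll}, each $x_v$ of positive dimension is a combination of classes $\phi(c)$ with $c$ basic. Each remaining $x_v$ is a multiple of a point class. Substitute these expressions into $\Gamma$, using trivalent graphs for all point classes. The resulting graphs contract to $\Gamma$ and are $N$-small, so the substitution does not change the element of $V_d^{[N]}(g,M)$. Each resulting term is a basic seed joined up by trivalent graphs, and so lies in the image of $\tilde\rho$.

\medskip
\noindent\textbf{Part (b).} The module $K_d\cap R_d^\circ$ is the image of $\ker\rho$ in $R_d$, so it is finitely generated. By \eqref{eq:AlmostAll} and \ref{F1}, it has finite codimension in $K_d$.

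\medskip
\noindent\textbf{Part (c).} Apart from the finitely many exceptions in \eqref{eq:AlmostAll}, the dimension of $V_d(g,[n])$ is the sum over $i$ of the dimensions of the genus $g$ parts of $\PP^i([n])/J^i([n])$. Genus and degree differ by a constant on each $\PP^i$. The result follows by applying Lemma \ref{lem:Noeth} to $\PP^i$ and to $J^i$.
\end{proof}

\section{A conjectural bound}\label{sec:Conj}

Let $N(d)$ be the least $N$ for which Theorem \ref{thm:Main} holds. The sizes of the seeds $\sigma_i$ are bounded explicitly in terms of $d$, but Lemma \ref{lem:Noeth} does not bound the generators of the $J^i$. Our proof therefore gives no upper bound on $N(d)$.

\begin{conj}
There is a constant $C$ such that $N(d)\le C(d+1)$ for all $d$. The same holds for the tautological groups in cohomology.
\end{conj}

The growth is at least linear, since the relations among the boundary divisors of $\Mbar_{0,d+4}$ force $N(d)\ge d+2$. For the full homology groups, Harer's theorem gives the bound $2d+2$. The eight-dimensional cohomological relation of \cite{CKPPPS} lives on $\Mbar_{2,14}$, where $2g-2+n=16$, so it also falls within this range.

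\end{document}
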